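\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\tg}{\tilde g}

\begin{document}

\title[Maximality of the generalized isomonodromic foliation]{Maximality of the Generalized Isomonodromic Foliation\\ for Connections of Arbitrary Ramified Type}
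\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inaba constructed an integrable generalized isomonodromic subbundle and a closed $2$-form on the moduli space of connections with logarithmic, generic unramified and generic ramified poles. We extend the construction to arbitrary formal types and prove that it is sharp: apart from the linear equation satisfied by the determinant, the $2$-form is the only transversal algebraic differential invariant of the foliation. In other words, the Galois groupoid is as large as possible. For arbitrary formal types we prove this for very general exponents, under a coprimality and a non-degeneracy condition. For the moduli spaces of Inaba which have an irregular pole and dimension greater than two, we prove it for all exponents. The proof uses WKB periods as formal first integrals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
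\tableofcontents

\section{Introduction}

Consider a meromorphic connection $\nabla$, with at least one pole, on a vector bundle $E$ of rank $r\geq2$ over a smooth complex projective curve $C$ of genus $g$. At a pole with local coordinate $z$, the formal completion of $\nabla$ is a sum of pieces of the form $dq_i+(\text{logarithmic connection})$, where $q_i$ is a polynomial in $z^{-1/r_i}$. We call the eigenvalues $\lambda_{ij}$ of the residues of the logarithmic parts the \emph{exponents}, and we denote their multiplicities by $n_{ij}$. The discrete data of this decomposition form the \emph{type} of the connection. For a fixed type and fixed exponents there is a family of moduli spaces $\pi_\T\colon M\to\T$. Its base $\T$, the space of time variables, parameterizes the pointed curves and the polynomials $q_i$. We write $2\tg$ for the dimension of the fibers.

The generalized isomonodromic deformation goes back to Jimbo, Miwa and Ueno \cite{JMU}, who treated generic unramified poles on $\mathbb P^1$. It was formulated on algebraic moduli spaces in higher genus by Inaba and Saito \cite{IS}, and for a class of ramified poles on $\mathbb P^1$ by Bremer and Sage \cite{BS}. On the side of Stokes data, general types are treated in \cite{Boalch,BDR}. In \cite{Inaba}, Inaba considers logarithmic, generic unramified and generic ramified poles in any genus. He constructs a splitting $\Psi\colon\pi_\T^*T_\T\to T_M$, and his main theorem \cite[Theorem~1.3]{Inaba} is the integrability
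\begin{equation}\label{eq:int}
 [\im\Psi,\im\Psi]\subset\im\Psi .
\end{equation}
He deduces that the relative symplectic form $\omega$ extends to a closed form $\omega^{\rm GIM}$ with kernel $\im\Psi$.

These results exhibit algebraic structures which are preserved by the deformation. Our purpose is to remove the genericity of the poles and to prove that no further structure is preserved. To state this, write $T_{M/\T}=\mathcal J\oplus\mathcal S$. The summand $\mathcal J$, of rank $2g$, is tangent to the twists by flat line bundles. The summand $\mathcal S$, of rank $2N$ with $N=\tg-g$, is tangent to the fibers of the determinant. Both are symplectic and are preserved by $\Psi$. For $k\geq1$, let $R_k\to M$ be the principal bundle whose points over $m$ consist of a symplectic basis of $\mathcal J_m^\vee$ and the $k$-jet of a Darboux chart, centered at $m$, of the fiber of the determinant. The vector fields $\Psi(v)$ lift canonically to $R_k$.

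\begin{Definition}
The foliation $\im\Psi$ is \emph{maximal} if, for every $k\geq1$, all rational first integrals of its lift to $R_k$ are constant.
\end{Definition}

Rational first integrals on frame bundles are the differential invariants which define the Galois groupoid of Malgrange \cite{Malgrange,CD}. For $g=0$, maximality says that this groupoid is transversally the full symplectic pseudogroup. For $g>0$, the only other invariants come from the splitting $\mathcal J\oplus\mathcal S$ and from the linearity of the equation for the determinant.

We call a type \emph{effective} if some time variable has a nontrivial Hitchin flow along $\mathcal S$ (Definition~\ref{def:eff}). Under the other assumptions of the next theorem, every type is effective when $g\geq1$. For $g=0$, Lemma~\ref{lem:eff} gives simple sufficient conditions.

\begin{Theorem}\label{thm:1}
Take any genus, any rank and any type.
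\begin{itemize}
\item[(1)] For all exponents, $M$ carries an algebraic generalized isomonodromic subbundle $\im\Psi$ satisfying \eqref{eq:int}.
\item[(2)] Assume that the exponents are very general, that the greatest common divisor of all the $n_{ij}$ is $1$, that $M\neq\varnothing$ and $\tg>\max(g,1)$, and that the type is effective. Then $M$ is irreducible, it has a relative symplectic form preserved by $\Psi$, and $\im\Psi$ is maximal.
\end{itemize}
\end{Theorem}

Part (1) is short, and the substance is in part (2). For the moduli spaces of \cite{Inaba} we need no assumption on the exponents.

\begin{Theorem}\label{thm:2}
Let $M=M^{\boldsymbol\alpha}_{\mathcal C,\mathcal D}(\lambda,\tilde\mu,\tilde\nu)$ be the moduli space of \cite{Inaba}, over a connected space $\T$. Assume that $r\geq2$, that some pole is irregular, and that $2r^2(g-1)+2+r(r-1)\deg\mathcal D>2$. Then, for all exponents and all weights $\boldsymbol\alpha$, the space $M$ is non-empty and irreducible, and $\im\Psi$ is maximal.
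\end{Theorem}

In particular, we obtain a sharp form of \eqref{eq:int}.

\begin{Corollary}\label{cor}
In the situation of Theorem~\ref{thm:1}\,(2) or Theorem~\ref{thm:2}, the following hold.
\begin{itemize}
\item[(1)] A saturated subsheaf $\mathcal G\subset T_M$ containing $\im\Psi$ satisfies $[\im\Psi,\mathcal G]\subset\mathcal G$ if and only if it is $\im\Psi$, $\im\Psi\oplus\mathcal J$, $\im\Psi\oplus\mathcal S$ or $T_M$.
\item[(2)] A closed rational $2$-form whose kernel contains $\im\Psi$ is a $\C$-linear combination of the $\mathcal J$-part and the $\mathcal S$-part of $\omega^{\rm GIM}$.
\item[(3)] The leaf through a very general point is Zariski dense in $M$.
\end{itemize}
\end{Corollary}

The closest earlier results concern the Painlev\'e equations, for which $\tg=1$. Maximality was proved by Casale \cite{Casale} for the first equation, by Cantat and Loray \cite{CL} for the sixth equation away from the Picard parameters, and by Casale and Davy \cite{CD} for all six equations with very general parameters. Nogueira and Reis \cite{NR} study the foliations which contain a Painlev\'e foliation.

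Some hypotheses are necessary. Three logarithmic poles on $\mathbb P^1$ give a non-effective type, whose leaves are algebraic. The dimension hypothesis in Theorem~\ref{thm:2} cannot be dropped, because the Picard case also occurs in rank three with an irregular pole \cite{Harnad}. For general types we do not determine the exceptional exponents, and we do not classify the non-effective types.

In Section~\ref{sec:moduli} we construct a moduli space of $\hbar$-connections and prove Theorem~\ref{thm:1}\,(1). For generic ramified poles, such a space is constructed by Inaba and Komyo \cite{IK}, who ask about the limit of the isomonodromic deformation as $\hbar\to0$. In Sections~\ref{sec:spec} and~\ref{sec:generic} we study the spectral curves which appear in this limit, and in Section~\ref{sec:mon} we compute their monodromy.

In Section~\ref{sec:formal} we show that WKB periods are formal first integrals in which every invariant tensor has constant coefficients. For the first Painlev\'e equation, these periods were used by Iwaki \cite{Iwaki} and by Bridgeland and Masoero \cite{BM}. In Section~\ref{sec:node} we show that, near a nodal spectral curve, one period contains the Stirling series. This phenomenon is classical, and we derive it from a normal form as in \cite{CP} and a difference equation as in \cite{KT}. In Section~\ref{sec:max}, maximality follows from the fact that the derivatives of the Stirling series are not rational.

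\section{Moduli space of $\hbar$-connections and generalized isomonodromic deformation}\label{sec:moduli}

Let $\mathcal H$ be an irreducible variety, smooth over the moduli stack of $n$-pointed curves of genus $g$, where $n\geq1$. Assume that a local coordinate $z$ is given along each marked point $x$. We denote the complement of the marked points by $U$ and the canonical bundle by $K$, and we put $f'=z\partial_zf$.

At each $x$ we fix positive integers $r_i$, $n_{ij}$ and $n_i=\sum_jn_{ij}$ with $\sum_ir_in_i=r$. Put $w_i^{r_i}=z$. We consider polynomials $q_i\in w_i^{-1}\C[w_i^{-1}]$ whose conjugates $q_i(\zeta w_i)$, $\zeta^{r_i}=1$, are all distinct, and we denote these conjugates by $q_a$. We fix an integer bound $m_x-1$ for their pole orders in $z$, and we fix the pole order $k_{ab}>0$ of each $q_a-q_b$. These numbers and the degree $d$ form the type. The tuples $q$ of a given type form an open cone $\mathcal Q$ in a vector space $\overline{\mathcal Q}$. We set $\T=\mathcal H\times\mathcal Q$. The exponents range over the affine space
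\[
 \mathsf L=\Big\{\lambda\ \Big|\ d+\sum_{x,i,j}n_{ij}\Big(r_i\lambda_{ij}+\frac{r_i-1}2\Big)=0\Big\},
\]
whose underlying vector space is denoted by $\mathsf L_0$. Fix $\lambda\in\mathsf L$ and $\mu\in\mathsf L_0$.

\begin{Definition}\label{def:conn}
An \emph{$\hbar$-connection} over $(t,\hbar)\in\T\times\mathbb A^1$ consists of
\begin{itemize}
\item[(i)] a bundle $E$ on $C$ of rank $r$ and degree $d$, with an algebraic operator $\nabla\colon E|_U\to E|_U\otimes K$ such that $\nabla(fe)=\hbar\,e\otimes df+f\nabla e$;
\item[(ii)] at each $x$, a decomposition $\widehat E=\bigoplus_i\widehat E_i$ into free $\C[[w_i]]$-modules of ranks $n_i$, such that $\nabla_{z\partial_z}-q_i'$ preserves $\widehat E_i$ and satisfies the same Leibniz rule over $\C[[w_i]]$;
\item[(iii)] filtrations of $\widehat E_i/w_i\widehat E_i$, preserved by this operator, with graded pieces of dimensions $n_{ij}$ on which it acts by $\mu_{ij}+\hbar\lambda_{ij}$.
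\end{itemize}
Families are defined in the same way.
\end{Definition}

To see that these are conditions of finite order, grade $\bigoplus_i\C((w_i))^{n_i}$ by $\deg w_i=1/r_i$. Let $\mathfrak g$ be its algebra of $\C((z))$-linear endomorphisms, with the induced completed grading. Let $\mathfrak l$ be the centralizer of $\prod_i\C((w_i))$ and let $\mathfrak m$ be its orthogonal complement for the trace. After we extract a root of $z$, the element $q$ becomes diagonal, $\mathfrak m$ becomes the sum of the off-diagonal blocks, and $\ad q'$ acts on the block $(a,b)$ by $z^{-k_{ab}}$ times a unit. Hence $\ad q'$ is invertible on $\mathfrak m$, and its inverse strictly raises the degree.

Let $\mathfrak p\subset\mathfrak l_0=\bigoplus_i\mathfrak{gl}_{n_i}$ be the stabilizer of the standard filtrations, $\mathfrak u$ its nilradical, and $\rho\in\mathfrak p$ the diagonal matrix with entries $\mu_{ij}+\hbar\lambda_{ij}$. Put
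\[
 \mathfrak h=\{u\in\mathfrak p\oplus\mathfrak g_{>0}\mid[q',u]\in\mathfrak g_{>0}\}
 =\mathfrak p\oplus\mathfrak l_{>0}\oplus(\ad q')^{-1}\mathfrak m_{>0},
 \qquad \mathfrak n=\mathfrak u\oplus\mathfrak g_{>0}.
\]
Then $\mathfrak h$ is an algebra which depends only on the type, and $\mathfrak n$ is a bimodule over it. The group $H=\mathfrak h^\times$ contains a congruence subgroup and preserves the set of operators
\begin{equation}\label{eq:form}
 \hbar z\partial_z+q'+\rho+\theta,\qquad\theta\in\mathfrak n.
\end{equation}

\begin{Lemma}\label{lem:split}
The data {\rm(ii)}, {\rm(iii)} are equivalent, also in families, to a reduction of the frames of $\widehat E$ to $H$ for which $\nabla_{z\partial_z}$ has the form \eqref{eq:form}. The datum {\rm(ii)} is determined by $(E,\nabla)$.
\end{Lemma}

\begin{proof}
The data (ii), (iii) amount to a reduction to $H\cap\mathfrak l$ for which $\theta\in\mathfrak n\cap\mathfrak l$. Given \eqref{eq:form}, suppose that the component $\theta_{\mathfrak m}$ lies in $\mathfrak m_{\geq c}$ with $c>0$. The gauge transformation $1-(\ad q')^{-1}\theta_{\mathfrak m}\in H$ replaces $\theta$ by $\theta-\theta_{\mathfrak m}$ modulo $\mathfrak g_{>c}$. By iteration we reach $\theta\in\mathfrak l$.

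If $u\in\mathfrak g$ intertwines two operators with $\theta\in\mathfrak l$, then the order of $[q',u_{\mathfrak m}]$ is at least that of $u_{\mathfrak m}$. So $u_{\mathfrak m}=0$, which gives the uniqueness.
\end{proof}

Thus the $\hbar$-connections form an algebraic stack. Let $X$ be the moduli algebraic space of those with $\End(E,\nabla)=\C$. In Theorem~\ref{thm:1}, $M$ means the fiber of $X$ over $\hbar=1$ for $\mu=0$.

Deformations are governed by the complex $\nabla\colon\mathcal F^0\to\mathcal F^1$ which is the de Rham complex of $\End E$ on $U$ and is $\mathfrak h\to\mathfrak n\,dz/z$ at each $x$. Local lifts exist by \eqref{eq:form}. Since $\mathfrak n^\perp\subset\mathfrak g_{\geq0}$, Serre duality embeds $\mathbf H^2(\mathcal F^\bullet)^\vee$ in $\End(E,\nabla)=\C$. So the only obstruction is that of the determinant, which vanishes by the equation of $\mathsf L$. Therefore $X$ is smooth over $\T\times\mathbb A^1$, and its relative dimension $2-\chi(\mathcal F^\bullet)$ depends only on the type.

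\begin{proof}[Proof of Theorem~\ref{thm:1}\,(1)]
We use the crystalline point of view of \cite{Simpson}. Let $t^0,t^1\in\T(R)$ agree modulo a nilpotent ideal of a $\C$-algebra $R$, and take a connection over $t^0$. Taylor's formula transports $(E,\nabla)|_U$ canonically to the curve over $t^1$. It also identifies the two connections on each punctured formal disk, when the disks are matched by $z$. The element $\exp(q_i^1-q_i^0)$ is a unit of $R((w_i))$, since the coefficients of the exponent are nilpotent. Multiply $\widehat E_i$ and its filtration by this unit, and glue the resulting lattice to the transported bundle. We get a connection over $t^1$.

This operation is functorial in $R$ and transitive in $t^0,t^1$. Hence it is a stratification of $M$ over $\T$, which defines a splitting $\Psi$ with $[\Psi(v_1),\Psi(v_2)]=\Psi([v_1,v_2])$.
\end{proof}

The three kinds of poles in \cite{Inaba} are the following: $q=0$ with all $n_{ij}=1$; $r$ unramified polynomials $q_i$ with all $k_{ab}=m_x-1$; and a single $q_i$ with $r_i=r$ and all $k_{ab}=m_x-1-1/r$. For these, Definition~\ref{def:conn} with $\hbar=1$, $\mu=0$ is equivalent to the structure used there, by \cite[Section~3 and Corollaries~4.3, 4.4]{Inaba}. To first order, our transport is the horizontal lift of \cite[Section~10]{Inaba}.

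For $\hbar\neq0$, division of $\nabla$ and $q$ by $\hbar$ identifies $X$ with the moduli space of connections with exponents $\lambda+\mu/\hbar$. So $\Psi(v)$ is also a rational vector field on $X$, and it annihilates $\hbar$. We treat two cases in parallel.

\smallskip
\emph{Case I} is the setting of Theorem~\ref{thm:1}\,(2). Let $k_0\subset\C$ be a countable algebraically closed field of definition of our data. We assume that $\lambda$ is a generic point of $\mathsf L$ over $k_0$, and we choose a generic point $\mu$ of $\mathsf L_0$.

\emph{Case II} is the setting of Theorem~\ref{thm:2}. Here $\lambda$ is arbitrary and $\mu=0$.
\smallskip

In Case II, $\Psi$ preserves the symplectic form $\omega$ by \cite[Corollary~11.8]{Inaba}. In Case I we have $r_i(\lambda_{ij}-\lambda_{ij'})\notin\mathbb Z$ for $j\neq j'$. So, at a point of $M$, the map $\nabla\colon\mathfrak h\to\mathfrak n\,dz/z$ is surjective and its kernel contains all horizontal elements of $\mathfrak g$. By the Mayer--Vietoris sequence, $\mathbf H^1(\mathcal F^\bullet)$ is the space of classes $[\theta]\in H^1_{\rm dR}(U,\End E)$ such that $\theta=\nabla u_x$ on each punctured formal disk. Poincar\'e duality gives the nondegenerate alternating form
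\[
 \omega(\theta,\tilde\theta)=\sum_x\res_x\Tr(u_x\tilde\theta).
\]
It depends only on the affine curve $U$ and on $(E,\nabla)|_U$. The transport does not change these up to isomorphism, so $\Psi$ preserves $\omega$. Its closedness will follow from \eqref{eq:darboux}.

\section{Spectral curves of arbitrary type}\label{sec:spec}

The divisor $X_0=\{\hbar=0\}$ parameterizes Higgs bundles. Let $\eta$ be the tautological $1$-form on $T^*U$, which we also use as the fiber variable. A characteristic polynomial has the form $P=\eta^r+p_1\eta^{r-1}+\dots+p_r$ with $p_k\in H^0(U,K^k)$. In each of the two cases we shall define a space $B_t$ of such polynomials, and a completion $\pi\colon\Sigma\to C$ of the curve $P=0$.

\begin{Proposition}\label{prop:spec}
In Cases I and II, $M$ is non-empty and irreducible, and the following hold for general $t\in\T$.
\begin{itemize}
\item[(1)] $B_t$ is an affine space of dimension $\tg$ under a vector space $\Lambda$. If $\Sigma$ is integral, then $\dot P\mapsto\dot\eta=-\dot P/P_\eta$ is an isomorphism $\Lambda\to H^0(\omega_\Sigma)$. The general $\Sigma$ is smooth and connected.
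\item[(2)] Over the locus of integral curves, the relative Picard scheme of the appropriate degree is an open subspace of $X_0$.
\item[(3)] Outside a closed subset of codimension two in $B_t$, the curves have only nodes. In Case I each singular one among them is irreducible and has exactly one node. In Case II some member is irreducible and has exactly one singular point, which is a node over $U$.
\end{itemize}
\end{Proposition}

We prove this in Case I here, and in Case II in the next section. Put $\nu_{ij}=dq_i+\mu_{ij}dz/z$. As in \cite{KS}, introduce a variable $\xi=\xi_{ij}$ near $x$ by
\[
 \eta=\nu_{ij}+\xi\,dw_i.
\]
Let $B_t$ be the set of polynomials $P$ which at each $x$ are, up to a factor independent of $\eta$, the product of all conjugates of monic polynomials $P_{ij}\in\C[[w_i]][\xi]$ of degrees $n_{ij}$. We complete the curve $P=0$ by the plane curves $P_{ij}=0$.

The numbers $\mu_{ij}$ are distinct for fixed $i$. Hence, at a point of $X_0$, Hensel's lemma splits $\widehat E_i$ into summands $\widehat E_{ij}$ on which $\xi$ acts without pole. Thus the points of $X_0$ are direct images of sheaves on the curves $\Sigma$. As in \cite{BNR}, this gives (2).

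\begin{Lemma}\label{lem:affine}
If $B_t\neq\varnothing$, then all its members are integral, and {\rm(1)} and {\rm(3)} hold.
\end{Lemma}

\begin{proof}
A factor of $P$ over $\C(C)$ has multiplicities $n'_{ij}\leq n_{ij}$, and the residue theorem gives $\sum r_in'_{ij}\mu_{ij}=0$. Since $\mu$ is generic, $n'$ is proportional to $n$. By the coprimality, the factor is trivial.

For a polynomial $\dot P$ of degree less than $r$, regular over $U$, expand $\dot P/P$ at $x$ in partial fractions. It is the sum of the conjugates of fractions $a_{ij}/P_{ij}$ with $\deg_\xi a_{ij}<n_{ij}$. Let $\Lambda$ be the space of those $\dot P$ for which all $a_{ij}$ belong to $\C[[w_i]][\xi]$. The usual description of the dualizing sheaf of a plane curve gives $\Lambda\cong H^0(\omega_\Sigma)$.

When it is expressed in one of the variables $\xi$, each of the other variables, conjugates included, has a pole at $z=0$ whose leading coefficient does not involve $\xi$. Hence, for $\tilde P\in B_t$, we have $\tilde P/P=(\tilde P_{ij}/P_{ij})(1+O(w_i))$, and so $\tilde P-P\in\Lambda$. Conversely, for $\dot P\in\Lambda$ we have
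\[
 (P+\dot P)/P=(P_{ij}+a_{ij}+O(w_i))/P_{ij}.
\]
By Hensel's lemma $P+\dot P$ has a monic factor of degree $n_{ij}$ in $\xi$, and these factors exhaust the degree $r$. Thus $B_t=P+\Lambda$.

The dualizing sheaf of an integral Gorenstein curve of positive genus has no base point. By Bertini's theorem the general $\Sigma$ is smooth. By (2), its genus is half the relative dimension of $X$, that is, $\tg$.

Near a general point of a hypersurface of singular members, the family has a simultaneous normalization $\widetilde\Sigma$. In a chart with $\eta=y\,dz$, a tangent vector to the hypersurface gives $\dot\eta=\dot y\,dz-\dot z\,dy$, and likewise in the charts $(w_i,\xi)$. This form is holomorphic on $\widetilde\Sigma$ and vanishes wherever $\widetilde\Sigma$ is not immersed. We get $\tg-1\geq1$ independent such forms. So $\widetilde\Sigma$ has genus $\tg-1$. It is immersed, since its canonical system has no base point. Hence $\Sigma$ has exactly one singular point, which is a node.
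\end{proof}

It remains to show that $B_t\neq\varnothing$ and that $M$ is irreducible. We use the method of \cite{BB,Groechenig}. Since $M$ is smooth over $\T$, it is enough to treat a fiber $M_t$ with $(t,\lambda)$ generic over $k_0$. Spread out the data over a ring of finite type. For a large prime $p$, specialize $(t,\lambda)$ to a geometric generic point in characteristic $p$.

Lemma~\ref{lem:split} remains valid there. Since $\lambda_{ij}-\lambda_{ij'}\notin\mathbb F_p$, each $\widehat E_i$ splits into summands $\widehat E_{ij}$ on which $\nabla-dq_i-\lambda_{ij}dz/z$ has no pole. The $p$-curvature in the direction $z\partial_z$ is therefore
\[
 (q_i')^p+(\lambda_{ij}^p-\lambda_{ij})+O(w_i^p)\qquad\text{on }\widehat E_{ij}.
\]
So its characteristic polynomial lies in the space $B^{(p)}$ attached to the Frobenius twist of $t$ and to $\mu=\lambda^p-\lambda$. These parameters are again generic. As $M_t\neq\varnothing$, we have $B^{(p)}\neq\varnothing$ for all large $p$. By constructibility, $B_t\neq\varnothing$ for general $t$ in characteristic zero.

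By Lemma~\ref{lem:affine}, $B^{(p)}$ is then an affine space of dimension $\tg$ whose members $\Sigma$ are integral curves of arithmetic genus $\tg$ with planar singularities. The crystalline differential operators on a smooth curve form an Azumaya algebra on the cotangent bundle of its Frobenius twist \cite{BB}. Glue the algebra of $U$ to those of the $w_i$-disks by the twists $dq_i+\lambda_{ij}dz/z$. This gives an Azumaya algebra on $\Sigma$, and it splits because $\Sigma$ is a curve over an algebraically closed field. By Morita equivalence, the connections of degree $d$ with spectral curve $\Sigma$ correspond to the torsion-free sheaves on $\Sigma$ of rank one and of a fixed degree. These form an irreducible variety of dimension $\tg$ \cite{AIK}.

It follows that any two open subsets of dimension $2\tg$ of the moduli space in characteristic $p$ dominate $B^{(p)}$ and intersect. Two components of the smooth space $M_t$ would give two disjoint such subsets for large $p$. So $M_t$ is irreducible, and Proposition~\ref{prop:spec} is proved in Case I.

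\section{Spectral curves of generic unramified or generic ramified type}\label{sec:generic}

We now consider Case II. Put $D=\sum m_xx$, $L=K(D)$ and $\ell=\deg L$. We have $\tg=r^2(g-1)+1+\binom r2\deg D$, and the assumptions leave three possibilities:
\[
 \text{(a) } r\geq3,\ (r-2)\ell\geq2;\qquad
 \text{(b) } r=2,\ \ell\geq3;\qquad
 \text{(c) } r=2,\ g=1,\ D=2x.
\]

Let $\chi_{t,\hbar}$ be the characteristic polynomial over $\mathcal O_D$ of the polar part of \eqref{eq:form} with $\theta=0$. At an irregular pole, condition (ii) of Definition~\ref{def:conn} is equivalent to requiring that $\nabla|_{m_xx}$ has this characteristic polynomial. Indeed, adding a holomorphic form in $w_i$ to the model does not change the polynomial modulo $z^{m_x}$. Conversely, a matrix with this polynomial is cyclic: either its leading eigenvalues are distinct, or its determinant has a simple zero after a scalar shift. So it is conjugate to the model modulo $z^{m_x}$, and Lemma~\ref{lem:split} applies.

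Let $B_t$ be the set of $P$ with $p_k\in H^0(L^k)$ and $P|_D=\chi_{t,0}$, and let $\Sigma$ be the curve $P=0$ in the total space of $L$. We have $H^1(KL^{k-1})=0$ for $k\geq2$, and the prescribed residues of $p_1$ vanish. So $B_t$ is a non-empty affine space under
\[
 \Lambda=\bigoplus_{k=1}^rH^0(KL^{k-1})\,\eta^{r-k}\cong H^0(\omega_\Sigma).
\]
Every $\Sigma$ is connected, has arithmetic genus $\tg$, and is smooth over the irregular poles. At a logarithmic pole, with $\eta=y\,dz/z$, its equation is
\begin{equation}\label{eq:log}
 y^r+z(a+by+cz+\cdots)=0.
\end{equation}
Since $KL^{r-1}$ has no base point, the general $\Sigma$ is smooth. This proves (1) of Proposition~\ref{prop:spec}. Assertion (2) follows from \cite{BNR}, because a line bundle on $\Sigma$ gives cyclic residues, and these determine the filtrations.

\begin{proof}[Proof of Proposition~\ref{prop:spec}\,(3) in Case II]
In case (a), $KL^{r-1}$ is very ample and $KL^{r-2}$ has no base point. So $\C P\oplus\Lambda$ embeds $Z=T^*U$ in a projective space. The dual variety of $Z$ is a hypersurface. Otherwise $Z$ would be ruled by lines, hence birational to $\Sigma\times\mathbb P^1$, contrary to $\tg>g$.

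In case (b), complete the square and write $\Sigma$ as $\eta^2=Q$. Here $Q$ ranges over $Q_0+H^0(KL)$, and $Q_0\notin H^0(KL)$ because of the irregular pole. These sections embed $Z=U$ in $\mathbb P^N$ with $N\geq2$, and again the dual variety is a hypersurface.

In both cases, the members which are singular over $U$ correspond to tangent hyperplanes. By biduality, the dual variety is not a hyperplane, and its general point gives exactly one singular point over $U$, which is a node. The other singular members lie in the hyperplanes $a=0$ of \eqref{eq:log}. On such a hyperplane, $b$ can be varied freely in case (a), and $c$ can be varied independently of $b$ in case (b). So its general member is nodal as well.

In case (c), the vanishing of the residues shows that $Q$ is a fixed multiple of $d\wp/du+a\wp+b$ or of $\wp^2+a\wp+b$, where $\wp(u)$ is the Weierstrass function. Only finitely many $(a,b)$ give a zero of order at least three. Some $(a,b)$ give exactly one multiple zero, of order two.

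Finally, a member with exactly one node is irreducible, because two complementary subcurves would have intersection number at least $(r-1)\ell\geq2$.
\end{proof}

To prove the irreducibility of $M$, note that $\chi_{t,\hbar}$ is defined for all $t\in\overline\T=\mathcal H\times\overline{\mathcal Q}$. Using it in place of (ii), we get a stack $\mathcal N$ over $\overline\T\times\mathbb A^1$. Simultaneous scaling of $(\nabla,q,\hbar)$ acts on $\mathcal N$, and the factor zero is allowed.

\begin{Lemma}\label{lem:dim}
On $\mathcal N\cap\{\hbar=0\}$, the fibers of the map to the space of pairs $(t,P)$ have dimension at most $\tg-1$.
\end{Lemma}

\begin{proof}
By scaling and semicontinuity, it is enough to consider nilpotent Higgs fields $\phi$. We follow Ginzburg \cite{Ginzburg}. Let $\mathcal P$ be the stack of bundles with a complete flag of direct summands of $E|_D$. It is smooth of dimension $\tg-1$.

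Dominate a component of the nilpotent locus by a smooth variety over which $E$ has a complete flag $E_\bullet$ of subbundles with $\phi E_k\subset E_{k+1}\otimes L$. Use $E_\bullet$ at the irregular poles, and the given filtrations at the logarithmic poles, to map this variety to $T^*\mathcal P$. After shrinking, the relative position of the two flags at each logarithmic pole is constant. The Kodaira--Spencer classes then come from endomorphisms preserving $E_\bullet$, so $\phi$ annihilates them. Thus the image lies generically in the conormal bundle of a smooth substack of $\mathcal P$, which has dimension $\tg-1$. Forgetting the auxiliary flags does not increase the dimension.
\end{proof}

Let $Y$ be a component of $M$. By \cite[Theorem~7.5]{Inaba}, it defines a substack of $\mathcal N$ of dimension $\dim\T+2\tg-1$. Let $\mathcal Y$ be the closure of its orbit under scaling. Then $\mathcal Y\cap\{\hbar=0\}$ is non-empty, so it has this same dimension. By Lemma~\ref{lem:dim}, it dominates the space of pairs $(t,P)$ and contains the Picard stack of the smooth curves. Since $\mathcal N$ is smooth there, $\mathcal Y$ is uniquely determined, and hence so is $Y$.

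Conversely, a line bundle on a smooth $\Sigma$ deforms to $\hbar\neq0$. The generic member of such a deformation is irreducible, because an invariant subbundle would specialize to a factor of $P$. It is therefore stable, and $M\neq\varnothing$. This completes the proof of Proposition~\ref{prop:spec}.

\section{Monodromy of the spectral curves}\label{sec:mon}

From now on we treat both cases together. Let $\B$ be the space of pairs $(t,P)$, with $t$ in a dense open subset of $\T$ as in Proposition~\ref{prop:spec}, for which $\Sigma$ is smooth. Let $h\colon X_0^\circ\to\B$ be the relative Picard scheme. We replace $X$ by its component containing $X_0^\circ$. Write
\[
 V=H_1(\Sigma,\C)=V_C\oplus V_P,
\]
where $V_C$ consists of the inverse images of cycles on $C$ and $V_P=\ker\pi_*$. Let $\Gamma$ be the monodromy group of $V$ over $\B$.

\begin{Proposition}\label{prop:mon}
The Zariski closure of $\Gamma$ is $\Sp(V_C)\times\Sp(V_P)$. Moreover, $B_t$ contains an irreducible curve with exactly one node, also in Case I.
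\end{Proposition}

\begin{proof}
The image of $\Gamma$ in $\Sp(V_C)$ is dense, because $\mathcal H$ dominates the moduli of curves. So it suffices to show that the monodromy group $\Gamma_t$ for a fixed $t$, which acts trivially on $V_C$, is dense in $\Sp(V_P)$.

The total space of the family over $B_t$ is birational to $T^*U\times\mathbb A^{\tg-1}$. By the semisimplicity theorem and the theorem of the fixed part \cite{Deligne}, $V$ is semisimple and its invariants have dimension $2g$. Thus $V_P\neq0$ has no invariants. In particular the singular members form a hypersurface, which gives the last assertion.

Consider the map $f\colon T^*U\to\mathbb P^{\tg}$ defined by $\C P\oplus\Lambda$. On $\Sigma$ it is the canonical map. So $f$ has degree one or two onto its image, and in the second case the general hyperplane section of the image is rational. Let $\mathcal I$ be the intersection complex of the closure of the image, with trivial coefficients in the first case and with coefficients in the sign character of $f$ in the second. It is a simple perverse sheaf, and its middle cohomology on a general hyperplane is $H^1(\Sigma)$.

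The Radon transform is an equivalence between the categories of perverse sheaves on a projective space and on its dual, both taken modulo constant sheaves \cite{Brylinski}. Hence $H^1(\Sigma)$ has at most one nontrivial irreducible constituent, and $V_P$ is irreducible.

The group $\Gamma_t$ is generated by loops around nodal curves, which act unipotently. So its closure is connected. It also contains a transvection. A connected irreducible subgroup of a symplectic group which contains a transvection is the whole group \cite[Theorem~1.4]{Katz}.
\end{proof}

Take a tangent vector $v$ of $\T$ and lift it to $\B$. Trivialize the first order deformation of $U$, and let $\delta_x$ be the Laurent vector field which compares this trivialization with the one given by $z$. The derivative $\dot\eta$ is holomorphic over $U$. Over $x$ it equals $d(\dot q+\eta(\delta_x))$ up to a holomorphic form. So it defines a class in $H^1(\Sigma,\C)$. Up to a nonzero constant factor, the cup product of this class with $\varpi\in H^0(\omega_\Sigma)$ is
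\begin{equation}\label{eq:kappa}
 \langle\kappa(v),\varpi\rangle:=\sum\res\big((\dot q+\eta(\delta_x))\,\varpi\big),
\end{equation}
where the sum runs over the points above the poles. This defines $\kappa(v)\in H^1(\mathcal O_\Sigma)$, the Hitchin flow of $v$.

\begin{Definition}\label{def:eff}
The type is \emph{effective} if, at a general point of $\B$, the number \eqref{eq:kappa} is nonzero for some $v$ and some $\varpi$ with $\Tr_\pi\varpi=0$.
\end{Definition}

\begin{Lemma}\label{lem:eff}
Each of the following conditions implies that the type is effective:
\begin{itemize}
\item[(1)] $g\geq1$;
\item[(2)] there are at least four poles, and all $n_{ij}$ equal $1$;
\item[(3)] at some pole, an index $i$ for which $r_i$ is largest satisfies $n_i=1$.
\end{itemize}
In particular, the type is effective in Case II.
\end{Lemma}

\begin{proof}
For any Laurent vector fields $\delta_x$, the functional $\varpi\mapsto\sum_x\res_x\delta_x\Tr_\pi(\eta\varpi)$ is of the form $\kappa(v)$. Indeed, it vanishes if the $\delta_x$ come from a vector field on $U$. If each $\delta_x$ vanishes at $x$, we take for $\dot q$ the polar part of $\delta_x(q)$. Modulo these two kinds, every tuple is the Kodaira--Spencer class of a tangent vector of $\mathcal H$. Hence $\varpi$ pairs nontrivially with some $\kappa(v)$ whenever $\Tr_\pi(\eta\varpi)\neq0$.

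Take a nonzero quadratic differential $a$ on $C$, holomorphic in case (1) and with at most simple poles at the marked points in case (2). Put $\varpi=aP_{\eta\eta}/P_\eta$. In Case II it is holomorphic because $aP_{\eta\eta}\in\Lambda$. In Case I it equals $(a/dw_i^2)\,P_{\xi\xi}\,dw_i/P_\xi$ over $x$, and $P_{\xi\xi}/P_\xi$ vanishes at $w_i=0$ if $n_{ij}=1$. So it is again holomorphic. Lagrange interpolation gives $\Tr_\pi\varpi=0$ and $\Tr_\pi(\eta\varpi)=r(r-1)a\neq0$.

In case (3) we may assume $g=0$. Since $k_{ab}\geq1/r_i$ at this pole, the variation $\dot q_i=w_i^{-1}$ is tangent to $\mathcal Q$. Then \eqref{eq:kappa} is the value of $\varpi/dw_i$ at a single point of $\Sigma$, which is nonzero for some $\varpi$.
\end{proof}

\begin{Lemma}\label{lem:dense}
A very general fiber of $h$ has no non-empty proper closed analytic subset which is invariant under the flows of all the $\kappa(v)$.
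\end{Lemma}

\begin{proof}
Such a subset would be invariant under the smallest abelian subvariety tangent to all the $\kappa(v)$. An abelian subvariety of a very general Jacobian is preserved by a subgroup of finite index of $\Gamma$. By Proposition~\ref{prop:mon}, a proper one is contained in $\pi^*\mathrm{Jac}(C)$ or in the Prym variety. Effectivity excludes the first possibility. If $g>0$, the second is excluded because $\Tr_\pi(\eta\,\pi^*\varpi_0)=-p_1\varpi_0\neq0$ for $0\neq\varpi_0\in H^0(K)$ and general $P$.
\end{proof}

\section{Formal first integrals}\label{sec:formal}

We work on the formal completion of $X$ along $X_0$, in the analytic topology. Near a point of $X_0^\circ$ we use coordinates $(t,b,\zeta,\hbar)$ such that $h=(t,b)$ on $X_0$.

Let $\Sigma^\circ\subset\pi^{-1}(U)$ be the locus where $\pi$ is unramified. There $\eta$ is a simple eigenvalue of the Higgs field. By formal block diagonalization \cite[Chapter~VII]{Wasow}, its eigenprojector extends uniquely to a horizontal projector $\Pi$ which is a power series in $\hbar$. For a loop $\gamma$ in $\Sigma^\circ$, choose a frame $e$ of $\im\Pi$ along $\gamma$ and put
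\[
 \nabla e=\hat\eta\,e,\qquad
 \hat a_\gamma=\int_\gamma\hat\eta=a_\gamma(t,b)+\hbar\,\theta_\gamma(t,b,\zeta)+\cdots,\qquad a_\gamma=\int_\gamma\eta .
\]
A change of $e$ changes $\hat a_\gamma$ by an element of $2\pi\sqrt{-1}\,\hbar\mathbb Z$. We extend the definition linearly to complex cycles.

At $\hbar=0$, the bundle $\im\Pi$ is the Poincar\'e bundle. Let $F$ be a fiber of $h$, and let $\sigma$ be a loop in $F$ with class in $H_1(F,\mathbb Z)=H_1(\Sigma,\mathbb Z)$. The degree of the Poincar\'e bundle on $\gamma\times\sigma$ is $\pm\gamma\cdot\sigma$. Hence continuation along $\sigma$ acts by
\begin{equation}\label{eq:period}
 \hat a_\gamma\longmapsto\hat a_\gamma\pm2\pi\sqrt{-1}\,\hbar\,(\gamma\cdot\sigma).
\end{equation}

\begin{Lemma}\label{lem:coord}
\begin{itemize}
\item[(1)] We have $\Psi(v)\hat a_\gamma=0$.
\item[(2)] If $\gamma$ runs through a basis of $V$, then the square matrix $(\partial_b\hat a_\gamma,\ \hbar^{-1}\partial_\zeta\hat a_\gamma)$ is invertible at $\hbar=0$.
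\item[(3)] The field $\hbar\Psi(v)$ is regular along $X_0^\circ$. Its restriction $Y_v$ is tangent to the fibers of $h$ and is a fixed nonzero multiple of $\kappa(v)$.
\end{itemize}
\end{Lemma}

\begin{proof}
By the construction of $\Psi$, the universal connection $\nabla/\hbar$ over $U$ extends to a flat connection in the directions of the curve and of $\Psi(v)$. Its coefficients are algebraic, so they have at most a pole along $\hbar=0$. The connection induced on $\im\Pi$ by projection has curvature $\Pi[\nabla_z\Pi,\nabla_v\Pi]\Pi$, which vanishes because $\nabla_z\Pi=0$. So its connection form is closed, and (1) follows.

Fix a fiber $F$, and let $V^0\subset V$ be the annihilator of $H^0(\omega_\Sigma)$. A class $\gamma$ lies in $V^0$ exactly when $\sigma\mapsto\gamma\cdot\sigma$ is the period map of a holomorphic $1$-form on $F$. By Proposition~\ref{prop:spec}\,(1), the map $\gamma\mapsto\partial_ba_\gamma$ is surjective with kernel $V^0$. For $\gamma\in V^0$, the restriction $\theta_\gamma|_F$ is therefore independent of the coordinates. By \eqref{eq:period}, the map $\gamma\mapsto d(\theta_\gamma|_F)$ is an isomorphism $V^0\to H^0(\Omega^1_F)$. So the matrix in (2) is block triangular, with invertible diagonal blocks.

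Write $\Psi(v)=\partial_v+\beta\,\partial_b+\hbar^{-1}\beta_1\partial_\zeta$. By (1) and (2), the coefficients $\beta$ and $\beta_1$ are regular. At $\hbar=0$ we get $Y_v\theta_\gamma=-\partial_va_\gamma=-\int_\gamma\dot\eta$ for $\gamma\in V^0$. This identifies $Y_v$ with a multiple of the image of $[\dot\eta]$ in $(V^0)^\vee=H^1(\mathcal O_\Sigma)$.
\end{proof}

For a small ball $W\subset\B$, let $\mathcal K_W$ be the field of sections over $h^{-1}(W)$ of the sheaf of formal Laurent series in $\hbar$ with meromorphic coefficients. By Taylor's formula, this sheaf does not depend on the coordinates. The field $\mathcal K_W$ contains $\C(X)$ and $\K:=\C((\hbar))$. In general $\hat a_\gamma$ does not belong to it, because of \eqref{eq:period}.

\begin{Proposition}\label{prop:key}
An element of $\mathcal K_W$ which is annihilated by all the $\Psi(v)$ belongs to $\K$.
\end{Proposition}

\begin{proof}
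After multiplication by a power of $\hbar$, the element is locally $f=f_0+\hbar f_1+\cdots$. It is enough to prove that $f_0$ is constant, for then we can subtract $f_0$ and repeat. To prove this we may shrink $W$.

We have $Y_vf_0=0$, so the polar divisor of $f_0$ is invariant under the $Y_v$. By Lemma~\ref{lem:dense} and the properness of $h$, it lies over a proper analytic subset of $W$. After shrinking, $f_0$ is a holomorphic function of $(t,b)$. The polar divisor of $f_1$ is now independent of the coordinates. The next term of the equation $\hbar\Psi(v)f=0$ shows that $Y_vf_1$ is holomorphic. So this divisor is invariant too, and we may assume that $f_1$ is holomorphic.

Fix a fiber $F$, and choose $\gamma\in V$ with $\partial_ba_\gamma=\partial_bf_0$ at $h(F)$. Then $(f_1-\theta_\gamma)|_F$ is independent of the coordinates. Its differential is a holomorphic $1$-form on $F$ with periods $\mp2\pi\sqrt{-1}\,\gamma\cdot\sigma$. Hence $\gamma\in V^0$, which means $\partial_bf_0=0$.

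Thus $f_0$ depends only on $t$. Consequently $f_1$ is a well-defined holomorphic function on $h^{-1}(W)$, and it is constant on the fibers. The equation $\partial_vf_0+Y_vf_1=0$ now gives $\partial_vf_0=0$.
\end{proof}

If $\gamma$ is homologous to zero in $\Sigma$, then $\hat a_\gamma$ is single-valued, hence constant by the proposition. So the relative differentials $d\hat a_\gamma$ depend only on $\gamma\in V$. They are single-valued, and by Lemma~\ref{lem:coord} they give a horizontal frame of the relative cotangent bundle over $\mathcal K_W$. By Proposition~\ref{prop:key}, a rational relative tensor preserved by $\Psi$ has coefficients in $\K$ in this frame. Continuation along paths in $\B$ shows that these coefficients form a $\Gamma$-invariant tensor.

Apply this to $\omega$. By Proposition~\ref{prop:mon}, there are bases $(\gamma_i)$ of $V_C\otimes\K$ and $(\gamma^P_i)$ of $V_P\otimes\K$, symplectic up to scalar factors, such that
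\begin{equation}\label{eq:darboux}
 \omega=\sum_{i=1}^gd\hat a_{\gamma_i}\wedge d\hat a_{\gamma_{g+i}}+\sum_{i=1}^Nd\hat a_{\gamma^P_i}\wedge d\hat a_{\gamma^P_{N+i}}.
\end{equation}
In particular $\omega$ is closed. For $\gamma\in V_C$, the series $\hat a_\gamma$ is a period of the determinant, so $d\hat a_\gamma$ vanishes on $\mathcal S$. A twist by a line bundle changes $\hat a_\gamma$ by a period along $\pi_*\gamma$, so $d\hat a_\gamma$ vanishes on $\mathcal J$ for $\gamma\in V_P$.

\section{Formal first integrals near a nodal spectral curve}\label{sec:node}

Take an irreducible spectral curve with exactly one node $o$, where $o$ lies over $U$ in Case II. Its vanishing cycle $\alpha$ is a nonzero element of $V_P$. Choose a line bundle on this curve, and let $(s,\hbar)$ be coordinates on $X$ centered at the corresponding point, such that $t$ depends only on $s$. Put $\widehat O=\C\{s\}[[\hbar]]$. The Stirling series
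\[
 \Phi(\tau)=\Big(\tau+\frac\hbar2\Big)\log\tau-\tau+\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}\,\hbar^{2k}\tau^{1-2k},
\]
where the $B_{2k}$ are the Bernoulli numbers, satisfies
\begin{equation}\label{eq:stirling}
 \Phi(\tau+\hbar)-\Phi(\tau)=\hbar\log(\tau+\hbar).
\end{equation}
Identities in this section hold order by order in $\hbar$, on neighborhoods which may depend on the order.

\begin{Proposition}\label{prop:node}
There is $\hat\tau\in\widehat O$, whose reduction modulo $\hbar$ is a coordinate defining the locus of singular curves, such that for a suitable orientation of $\alpha$ and all $\gamma\in V$,
\[
 \hat a_\gamma=g_\gamma+(\gamma\cdot\alpha)\,\Phi(\hat\tau)\quad\text{with }g_\gamma\in\widehat O,
 \qquad d\hat a_\alpha=\pm2\pi\sqrt{-1}\,d\hat\tau .
\]
\end{Proposition}

\begin{proof}
If $o$ lies over $U$, take coordinates $(z,y)$ near $o$ with $\eta=y\,dz$. Otherwise we are in Case I, and we use $(w_i,\xi)$ instead of $(z,y)$. In that case we replace $(E,\nabla)$ by the summand $\widehat E_{ij}$ with the $\hbar$-connection $\nabla-\nu_{ij}-\hbar\lambda_{ij}dz/z$, which has no pole. This summand converges modulo each power of $\hbar$. Indeed, its projector is an eigenprojector at order zero, and the higher terms are obtained by solving linear algebraic equations. The subtracted scalar form contributes only elements of $\widehat O$ to the integrals below.

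Since the spectral sheaf is invertible, there is a cyclic section $e$. It is annihilated by an operator $\hat P$ which reduces modulo $\hbar$ to the equation of the spectral curve. With the frame $\Pi e$, the expression $\exp(\hbar^{-1}\int\hat\eta)$ is the WKB solution of $\hat P$. We regard $\hat P$ as an element of the algebra of power series in $\hbar$, whose coefficients are holomorphic germs in $(z,y,s)$ at $(o,0)$, with the product $\sum_k\frac{\hbar^k}{k!}\partial_y^kf\,\partial_z^kg$. This algebra acts on WKB expressions, with $y$ acting as $\hbar\partial_z$.

We claim that there are elements $\hat u_\pm$, a unit $\hat c$ and $\hat\tau\in\widehat O$ such that
\begin{equation}\label{eq:normal}
 \hat P=\hat c\,(\hat u_+\hat u_--\hat\tau),\qquad[\hat u_-,\hat u_+]=\hbar .
\end{equation}
By the Morse lemma, the symbol of $\hat P$ is $u_+u_--c_0(s)$ in suitable coordinates. Every germ can be written as
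\begin{equation}\label{eq:decomp}
 f=f_0(u_+u_-,s)+(u_+\partial_{u_+}-u_-\partial_{u_-})f_1 .
\end{equation}
Apply this to the unit $f$ defined by $dy\wedge dz=f\,du_-\wedge du_+$. Put $\tilde u_+=u_+e^{f_1/f_0}$ and $\tilde u_-=\tilde u_+^{-1}\int_0^{u_+u_-}f_0$. Then $d\tilde u_-\wedge d\tilde u_+=dy\wedge dz$. We rename these coordinates $u_\pm$. The symbol becomes a unit times $u_+u_--\tau_0(s)$. We have $d\tau_0\neq0$, because some element of $\Lambda=H^0(\omega_\Sigma)$ does not vanish at $o$.

Correcting $u_-$ order by order, we obtain $[\hat u_-,\hat u_+]=\hbar$. Suppose that the first equation of \eqref{eq:normal} holds up to an error $\hbar^k\hat cf$ with $k\geq1$, and decompose $f$ as in \eqref{eq:decomp}. Division of $f_0$ by $u_+u_--\tau_0$ shows that $f_0$ can be absorbed in $\hat c$ and $\hat\tau$. The other term is removed by applying $\exp(\pm\hbar^{k-1}\ad f_1)$ to $\hat u_+$ and $\hat u_-$. This proves \eqref{eq:normal}.

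Now let $\tau$ be an independent variable, and let $\psi_\tau$ be the WKB solution of $(\hat u_+\hat u_--\tau)\psi_\tau=0$ on the annulus $u_+u_-=\tau$, away from the ramification points of $z$. It is unique up to a factor independent of $z$. Take a path $\beta$ across the annulus, from a point near the $u_-$-axis to a point near the $u_+$-axis. We keep the values of $z$ at its endpoints fixed and different from $z(o)$. Put $A(\tau)=\hbar\int_\beta d\log\psi_\tau$.

Write $\hat u_+\psi_\tau=\rho_+\psi_\tau$ and $\hat u_-\psi_{\tau+\hbar}=\rho_-\psi_{\tau+\hbar}$, so that $\rho_\pm=u_\pm+O(\hbar)$. By \eqref{eq:normal}, the expression $\hat u_+\psi_\tau$ is a solution for $\tau+\hbar$, and $\rho_-\rho_+=\tau+\hbar$. The value of $\rho_+$ at the end of $\beta$ and the value of $\rho_-$ at its beginning are units of $\C\{\tau,s\}[[\hbar]]$. Hence
\[
 A(\tau+\hbar)-A(\tau)=\hbar\int_\beta d\log\rho_+\in-\hbar\log(\tau+\hbar)+\hbar\,\C\{\tau,s\}[[\hbar]].
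\]
The operator $(e^{\hbar\partial_\tau}-1)/\hbar$ is $\partial_\tau$ times an invertible series in $\hbar\partial_\tau$. By \eqref{eq:stirling}, the derivative $\partial_\tau(A+\Phi)$ therefore lies in $\C\{\tau,s\}[[\hbar]]$. Integrating from a fixed $\tau\neq0$, we see that $A+\Phi$ does too.

Up to a fixed sign, a cycle $\gamma$ is the sum of $\gamma\cdot\alpha$ copies of $\beta$ and of a chain which stays away from the node. The latter contributes an element of $\widehat O$. Substituting $\tau=\hat\tau$ gives the first formula. To get the second, continue the first once around $\tau_0=0$ and use the Picard--Lefschetz formula.
\end{proof}

\begin{Lemma}\label{lem:gamma}
For $j\geq2$, the derivative $\Phi^{(j)}(\hat\tau)$ does not belong to the fraction field $\F$ of $\widehat O$.
\end{Lemma}

\begin{proof}
After an automorphism of $\widehat O$, we may assume that $\hat\tau$ is the coordinate $\tau=s_1$. Suppose that $f\Phi^{(j)}=\tilde f$ with $f,\tilde f\in\widehat O$ and $f\neq0$. Taking the coefficient of a suitable monomial in the other variables, we may assume that $f,\tilde f\in\C[[\tau,\hbar]]$.

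We have $\Phi^{(j)}(\tau)=\hbar^{1-j}\phi(\tau/\hbar)$ with $\phi(x)\in\C[[x^{-1}]]$. Comparing the homogeneous terms of lowest degree shows that $\phi$ is rational. By \eqref{eq:stirling},
\[
 \phi(x+1)-\phi(x)=(-1)^{j-1}(j-1)!\,(x+1)^{-j}.
\]
For a rational $\phi$, the coefficients of $(x-c)^{-j}$ on the left-hand side have sum zero over $c\in\C$. This is a contradiction.
\end{proof}

\section{Maximality of the generalized isomonodromic foliation}\label{sec:max}

\begin{proof}[Proof of Theorem~\ref{thm:1}\,(2) and Theorem~\ref{thm:2}]
The irreducibility is contained in Proposition~\ref{prop:spec}. The generic fiber of $X\to\mathbb A^1$ is birational to the moduli space over $\C(\hbar)$ with exponents $\lambda+\mu/\hbar$. In Case II this is a base extension of $M$. In Case I, both $\lambda$ and $\lambda+\mu/\hbar$ are generic over $k_0$, so this space and $M$ are base extensions of one space over $k_0(\mathsf L)$. Closedness of $\omega$ and the existence of a nonconstant rational first integral do not depend on such extensions. In particular $\omega$ is closed on $M$, by \eqref{eq:darboux}. It remains to show that a rational first integral $I$ on the bundle $R_k$ over $X$ belongs to $\K$.

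The structure group of $R_k$ is $G=\Sp_{2g}\times G_k$, where $G_k$ is the group of $k$-jets of symplectic automorphisms of $(\C^{2N},0)$. It is a connected rational variety. In terms of Hamiltonians,
\[
 \operatorname{Lie}G_k=\bigoplus_{j=1}^k\Sym^{j+1}\C^{2N},
\]
and the summands are pairwise non-isomorphic irreducible representations of $\Sp_{2N}$.

The coordinates in \eqref{eq:darboux} define a $\mathcal K_W$-valued point $\hat{\mathsf a}$ of $R_k$, which is horizontal by Lemma~\ref{lem:coord}. Put $I_0(u)=I(u\circ\hat{\mathsf a})\in\mathcal K_W(G)$. The derivations $\Psi(v)$ annihilate $I_0$ and act only on its coefficients. Write $I_0$ as a reduced fraction in rational coordinates on $G$, with one coefficient equal to $1$. Then all its coefficients are annihilated, and Proposition~\ref{prop:key} gives $I_0\in\K(G)$. Consider the closed subgroup
\[
 G'=\{\sigma\in G\mid I_0(u\sigma)=I_0(u)\},
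\]
which is defined over $\K$. Continuation along loops in $\B$ shows that $G'$ contains $\Gamma$. By Proposition~\ref{prop:mon}, it contains $\Sp_{2g}\times\Sp_{2N}$.

Now continue to the neighborhood of the nodal curve. By Proposition~\ref{prop:node}, we have $\hat{\mathsf a}=\sigma_\Phi\circ\mathsf g$. Here $\mathsf g$ is the jet defined by the functions $g_\gamma$, and
\[
 \sigma_\Phi=\exp\Big(c\sum_{j=1}^k\Phi^{(j)}(\hat\tau)\,\frac{x^{j+1}}{(j+1)!}\Big)\in G_k,
\]
where $c\in\K^\times$ and $x\neq0$ is the linear form corresponding to $d\hat\tau$. Since $\sigma_\Phi$ is symplectic, $\mathsf g$ is a point of $R_k$, and it is defined over $\F$. Hence
\[
 I_0(u\sigma_\Phi^{-1})=I(u\circ\mathsf g)\in\F(G).
\]

Fix $j$ with $2\leq j\leq k$. Let $\Omega$ be an algebraic closure of the field generated over $\F$ by the $\Phi^{(l)}(\hat\tau)$. By Lemma~\ref{lem:gamma}, there is an automorphism $\iota$ of $\Omega$ over $\F$ which moves $\Phi^{(j)}(\hat\tau)$. Applying $\iota$ to the last formula, we get $\sigma_\Phi\,\iota(\sigma_\Phi)^{-1}\in G'(\Omega)$. This element is unipotent, so its logarithm
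\[
 c\sum_{l=1}^k\big(\Phi^{(l)}(\hat\tau)-\iota\Phi^{(l)}(\hat\tau)\big)\frac{x^{l+1}}{(l+1)!}
\]
belongs to $\operatorname{Lie}G'\otimes\Omega$. Its component of degree $j+1$ is nonzero. Since $\operatorname{Lie}G'$ is stable under $\Sp_{2N}$, it contains all of $\Sym^{j+1}$. Thus $G'=G$, and $I_0$ is an element of $\K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The four subsheaves in (1) satisfy the condition, by \eqref{eq:int} and the invariance of $\mathcal J$ and $\mathcal S$. Conversely, if $\mathcal G$ satisfies it, then $\mathcal G\cap T_{M/\T}$ is preserved by $\Psi$. Expressing this subspace in a frame gives a rational map from $R_1$ to a Grassmannian which is constant along the leaves. By maximality the map is constant. Its value is then a subrepresentation of $\C^{2g}\oplus\C^{2N}$ under $\Sp_{2g}\times\Sp_{2N}$, which proves (1).

A form as in (2) is preserved by $\Psi$, by Cartan's formula. The same argument shows that its coefficients in a frame form a constant invariant element of $\bigwedge^2(\C^{2g}\oplus\C^{2N})$. This proves (2).

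Finally, $\im\Psi$ has no nonconstant rational first integral on $M$. By a theorem of Bonnet \cite{Bonnet}, the leaf of such a foliation through a very general point is Zariski dense.
\end{proof}

\end{document}
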